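\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\flow}{\mathcal{F}}
\newcommand{\genflow}{\mathfrak{F}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}{Corollary}[proposition]

\title{Travelling Times Determine Both the Metric and Generic Strictly Convex Obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $(S,g)$ be a compact, simply connected Riemannian manifold of dimension $m\geq3$ with non-positive curvature and strictly convex boundary. We show that for a $C^\infty$-generic finite union $K$ of disjoint strictly convex obstacles in $S$, the travelling times of billiard rays determine the obstacles \emph{and the metric outside them}, up to isometry. The result is global. It holds for every such metric $g$ and any number of obstacles, without a no-eclipse condition, and the competing metric and obstacles are assumed neither generic nor close to $(g,K)$. Earlier uniqueness theorems for these data required the metric to be known.
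\end{abstract}

\begin{quote}
{\bf MSC Classification (2020):} 53C24, 37C83, 37D40, 35R30.
\end{quote}

\noindent
A billiard ray in a Riemannian manifold follows geodesics and is mirrored whenever it meets an obstacle. For strictly convex obstacles in non-positive curvature this motion is a dispersing billiard in the sense of Sinai \cite{Si}. An observer on a surrounding hypersurface can record where rays enter, where they leave and how long they take. The inverse problem is to recover the interior from these travelling times.

Two halves of this problem have been studied separately. When the metric is known one asks for the obstacles. Uniqueness theorems of this kind were given for unions of convex bodies in $\reals^m$ by Noakes and Stoyanov \cite{NS}, for non-trapping obstacles by Stoyanov \cite{St}, and for convex obstacles in Riemannian manifolds by Gurfinkel, Noakes and Stoyanov \cite{GNS1,GNS2}. When there are no obstacles one asks for the metric. This is the lens rigidity problem, which Stefanov, Uhlmann and Vasy \cite{SUV} solved for $m\geq3$ in the presence of a strictly convex function. The joint problem is posed by Ilmavirta and Paternain \cite{IP}, who, following \cite{IS}, solve its linearisation for one obstacle. Two or more obstacles trap rays, and they reflect rays from the unknown region back into it, so the layer stripping of \cite{SUV} does not apply directly. For the related case of smooth manifolds with hyperbolic trapping, the results of \cite{Gu,CGL} in dimension $m\geq 3$ concern deformations or nearby metrics. In this paper we solve the joint problem globally, for every non-positively curved metric and generic obstacles.

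Throughout, $m\geq3$, all manifolds and metrics are $C^\infty$, and \emph{strictly convex} means having positive definite second fundamental form. Let $(S,g)$ be a compact, connected, simply connected $m$-dimensional manifold with strictly convex boundary and non-positive sectional curvature. The curvature assumption is condition (A) of \cite{GNS2}. An \emph{obstacle} is a non-empty finite union $K$ of disjoint, compact, connected, strictly convex domains in the interior of $S$. We call $(S,g,K)$ a \emph{scatterer} and put $S_K=\overline{S\setminus K}$. Its set of \emph{travelling times} is
\[
\sT_K=\{(x,y,t)\in\partial S\times\partial S\times\reals^+:\text{ some billiard ray of length $t$ in $S_K$ runs from $x$ to $y$}\}.
\]
Rays reflect on $\partial K$ and stop at $\partial S$. The obstacles in $(S,g)$ form a Baire space $\mathcal O(S,g)$ in the $C^\infty$ topology.

\begin{restatable}{theorem}{mainthm}\label{thm:main}
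For every $(S,g)$ as above there is a residual set $\mathcal R\subseteq\mathcal O(S,g)$ with the following property. If $K\in\mathcal R$ and $(S',g',L)$ is any scatterer with $\partial S'=\partial S$ and $\sT_L=\sT_K$, then there is an isometry $(S_K,g)\to(S'_L,g')$ which fixes $\partial S$ pointwise.
\end{restatable}

\noindent
If $(S',g')=(S,g)$ the isometry is the identity, so $K=L$. If $S=S'\subset\reals^m$ and both metrics are conformally Euclidean, it is again the identity by Liouville's theorem. Thus an unknown sound speed and unknown obstacles are determined together, with no gauge freedom. We do not know whether genericity can be dropped. We do not treat $m=2$ or the positive curvature condition (B) of \cite{GNS2}.

The idea is that a generic smooth boundary carries faint corrugations at a sparse sequence of scales, and these label the points of reflection. We show that another scatterer can reproduce the labels only if rays through a common point of $\partial K$ correspond to rays through a common point. The main obstacle to this is that $g'$ may be much rougher than the corrugations; a Pestov identity overcomes it. Testing a superposition against high frequency oscillations is an idea from the work of Vitushkin and Henkin \cite{VH} and Kaufman \cite{Ka}. Once the labels are available, the local theorem of \cite{SUV} can be carried past the obstacles.

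\section{Preliminary Results}

Unit tangent vectors will be called \emph{states}. Let $\flow_t$ be the geodesic flow of $S$, which ignores $K$, and let $\genflow_t^K$ be the billiard flow. The latter is continuous, preserves Liouville measure, and preserves the Liouville $1$-form wherever it is smooth. A \emph{flight} is a maximal geodesic piece of a ray, and $\nu$ is the outward unit normal of $\partial K$.

We fix a smooth strictly convex function $f\leq0$ on $S$ which vanishes exactly on $\partial S$ and has no critical point in $S_K$. To obtain one, let $d_0$ be the distance to $\partial S$ and let $o$ be an interior point of $K$. Near $\partial S$ the function $d_0^2-d_0$ is strictly convex. Take its regularised maximum with $-\varepsilon_1+\varepsilon_2\dist(o,\cdot)^2$, where $0<\varepsilon_2\ll\varepsilon_1\ll1$.

The rays near a ray without tangencies form a symplectic manifold whose tangent vectors are the normal Jacobi fields $J$. At a reflection with angle $\theta$ to the normal, $J$ and $J'$ are reflected, and $J'$ receives the increment dual to
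\begin{equation}\label{eq:kick}
Y\longmapsto 2\cos\theta\;\mathrm{II}(\widehat J,\widehat Y).
\end{equation}
Here the hat denotes projection to $T\partial K$ along the ray, so $|Y|\leq|\widehat Y|\leq|Y|/\cos\theta$. Since the curvature is non-positive, $|J|$ is a convex function of time. In particular
\begin{equation}\label{eq:noconj}
J(t_0)=0\quad\Longrightarrow\quad|J(t)|\geq|t-t_0|\,|J'(t_0)|.
\end{equation}
Let $V_t$ be the Lagrangian subspace of fields vanishing at time $t$. By \eqref{eq:noconj}, $V_t\cap V_{t'}=0$ for $t\neq t'$.

If a finite ray has tangencies, we may let nearby rays pass unreflected through the obstacles at those points. This gives a smooth \emph{virtual family}, which depends only on the sequence of components hit transversally. There are countably many virtual families, and \eqref{eq:noconj} holds in each. The members with a tangency near time $t$ form a smooth hypersurface with tangent space $\{\langle J(t),\nu\rangle=0\}$. Its characteristic line is spanned by the field with $J(t)=0$ and $J'(t)=\nu$. By \eqref{eq:noconj}, the hypersurfaces belonging to two different tangencies are transversal.

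Suppose that $\sT_K=\sT_L$. The least travelling time between nearby points of $\partial S$ is their distance. So the boundary distance functions agree near the diagonal, and $g=g'$ on $T\partial S$. We identify states over $\partial S$ by their tangential and normal components. An entry vector is \emph{regular} for a scatterer if its ray exits and has no tangencies. It is \emph{matched} if it is regular for both scatterers and the two exit maps agree near it. We then also call its $K$-ray and $L$-ray matched, and identify their Jacobi fields by the initial data.

\begin{proposition}\label{prop:matched}
If $\sT_K=\sT_L$, the matched vectors are open and dense among the regular vectors of either scatterer.
\end{proposition}
\begin{proof}
By \eqref{eq:noconj}, the endpoints $(x,y)$ are local coordinates on any virtual family of rays from $\partial S$ to $\partial S$. Let $T(x,y)$ be the length function on a small open set of regular $L$-rays. The endpoints of $K$-rays with tangencies lie in countably many hypersurfaces. At any other pair, $T$ equals one of countably many local length functions of regular $K$-rays. By Baire's theorem $T$ agrees with one of them on an open set. The differential of a length function gives the entry and exit vectors, so these rays are matched. The argument is symmetric in $K$ and $L$.
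\end{proof}

The next fact turns infinitesimal focusing into actual focusing. It uses $m\geq3$.

\begin{proposition}\label{prop:focus}
Let $\gamma_v$, $v\in W$, be a smooth family of rays without tangencies, defined on a common open time interval, where $W$ is connected and $\dim W=m-1$. Suppose that for each $v$ the variation fields of the family form a space $V_{t(v)}$. Then $t(v)$ and $P(v)=\gamma_v(t(v))$ are constant.
\end{proposition}
\begin{proof}
By \eqref{eq:noconj}, $t$ is continuous. On the open set where $P\notin\partial K$ it is smooth, being a simple zero of $\langle J,J'\rangle$, and $dP=\dot\gamma\,dt$. Suppose $dt\neq0$ somewhere on this set. Then locally $P$ is a function of $t$ and $\dot\gamma=dP/dt$. So the rays coincide along the level sets of $t$, which have dimension $m-2\geq1$. This is impossible, since the variation fields span a space of dimension $m-1$. Hence $t$ and $P$ are locally constant on $\{P\notin\partial K\}$, and each component of this set is closed. If the set is non-empty we are done. Otherwise $t$ is a reflection time, hence smooth, and $dP=\dot\gamma\,dt$ is tangent to $\partial K$. This forces $dt=0$ and $dP=0$.
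\end{proof}

\begin{proposition}[{\cite[Theorem 1.1]{SUV}}]\label{prop:suv}
Let $g,\hat g$ be metrics on a manifold of dimension at least $3$ whose boundary is strictly convex at $p$ for both. If their boundary distance functions agree near $(p,p)$, then near $p$ there is a diffeomorphism $\vartheta$ which fixes the boundary pointwise and satisfies $g=\vartheta^*\hat g$.
\end{proposition}

\section{Eliminating Open Sets of Trapped Rays}

Travelling times say nothing about trapped rays, so we need these to be nowhere dense. Since trapped rays may have tangencies, this requires an argument. We use the expansion of convex fronts and the estimate for short fronts from the work of Sinai and Chernov \cite{Si,SC}. No connectedness property of the non-trapped set is needed.

Put $f_K=\max_Kf<0$. A ray in $\{f>f_K\}$ along which $f$ is non-decreasing must exit. So the set $\mathrm{Tr}$ of states trapped in both time directions is a compact subset of $\{f\leq f_K\}$. Let $Y$ be the set of states at distance greater than $d$ from $\partial S_K$. We take $d$ so small that $Y$ is connected and contains all states over $\{f=f_K/2\}$, and that every flight with an end on $\partial K$ spends time at least $d$ in $Y$.

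There are $\xi\in\mathbb N$ and $\theta_0<\pi/2$ such that among any $\xi$ consecutive reflections one has angle at most $\theta_0$. Otherwise a limit of rays would be an infinite geodesic in $S$ (cf.\ \cite{GNS1}). By \eqref{eq:kick} and convexity there are then $c_1,a>0$ such that a Jacobi field with $\langle J,J'\rangle\geq0$ grows by a factor at least $c_1e^{an}$ during the next $n$ flights.

A \emph{front of radius $r$ centred at $w$} is a unit normal field on an intrinsic ball of radius $r$ in a hypersurface, with value $w$ at the centre. It is \emph{diverging} if its principal curvatures lie in $[0,k_2]$, and \emph{converging} if its reverse is diverging. By \eqref{eq:kick} and the Riccati equation we can choose $k_2$ so large that, in the absence of tangencies, images of diverging fronts are diverging wherever they are at distance at least $d/4$ from $\partial K$. If the initial curvatures are at least $1$, they stay above some fixed $k_1>0$.

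For a flight $\ell$, let $\varrho(\ell)$ be the distance from its geodesic to the set of geodesics tangent to $\partial K$. It is measured in a fixed metric on the manifold of oriented geodesics of $S$.

\begin{lemma}\label{lem:growth}
There is $C_1$ such that the following holds for small $\delta$. Let a ray in $\{f\leq f_K/2\}$ run from $w$ to $w^*$ along flights $\ell_0,\dots,\ell_n$, where $w$ and $w^*$ are at distance at least $d/2$ from $\partial K$. Suppose $\varrho(\ell_j)>C_1\delta e^{-a(n-j)}$ for all $j$. Then the image of a diverging front of radius $r$ centred at $w$ contains a diverging front of radius $\min\{\delta,c_1e^{an}r\}$ centred at $w^*$. The $j$-th flights of its rays lie within $\frac12C_1\delta e^{-a(n-j)}$ of $\ell_j$.
\end{lemma}
\begin{proof}
Let $W$ be the component of $w$ in the part of the front whose rays have no tangency up to the final time. Consider a curve in the image of $W$ which starts at $w^*$ and is shorter than the stated radius. Its preimage in $W$ is shorter than $r$. At a time when $\ell_j$ is at distance at least $d/2$ from $\partial K$, its preimage has length $O(\delta e^{-a(n-j)})$ and lies in a front of bounded curvature. So for suitable $C_1$ the $j$-th flights stay within $\frac12C_1\delta e^{-a(n-j)}$ of $\ell_j$, and hence away from tangency. Thus the curve cannot approach the boundary of the image of $W$.
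\end{proof}

\begin{proposition}\label{prop:dense}
In every scatterer, the states on regular rays form an open dense set.
\end{proposition}
\begin{proof}
By invariance of Liouville measure, the states trapped in exactly one direction form a null set. So do the states whose rays have a tangency. It therefore suffices to show that $U=\operatorname{int}\mathrm{Tr}$ is empty. Suppose it is not.

Let $F_\delta\subseteq\mathrm{Tr}$ be the closure of the set of centres in $Y$ of converging fronts of radius $\delta$ contained in $U$. Let $U^*$ be the union of the rays which meet $Y\cap F_\delta$ for some $\delta>0$. It is an invariant Borel set with $U\subseteq U^*\subseteq\mathrm{Tr}$. Call a state on a flight $\ell_0$ \emph{$\delta$-good} if all past and future flights of its ray satisfy $\varrho(\ell_j)>C_1\delta e^{-a|j|}$. For each $j$, the states with $\varrho(\ell_j)\leq\epsilon$ have measure $O(\epsilon)$, uniformly in $j$ by invariance. So the states of $Y$ which are not $\delta$-good have measure $O(\delta)$.

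\emph{Almost every $\delta$-good $w\in U^*\cap Y$ lies in $F_\delta$.} By Poincar\'e recurrence, the ray of $w$ meets $Y\cap F_r$ at arbitrarily large times, for some fixed $r>0$. Apply Lemma~\ref{lem:growth} in reversed time to converging fronts in $U$ centred near one of these late states. This gives fronts of radius $\delta$ in $U$ centred arbitrarily close to $w$.

\emph{For a small constant $c_2$, almost every $\delta$-good $w\in Y$ within $c_2\delta$ of $F_\delta$ lies in $U^*$.} Let $\Pi\subseteq U$ be a converging front of radius $\delta$ centred within $2c_2\delta$ of $w$. Take a state $w_n\in Y$ on a past flight $\ell_{-n}$, and a diverging front of fixed radius centred there with curvatures at least $1$. By Lemma~\ref{lem:growth} its image contains a front $\Sigma$ of radius $\delta$ centred at $w$. In position and momentum coordinates on a local cross-section, $\Sigma$ and $\Pi$ are graphs of Lipschitz maps. The difference of these maps is uniformly strongly monotone, because $k_1>0$, and is $O(c_2\delta)$ at the centre. For small $c_2$ it therefore has a zero. So $\Pi$ contains a state within $\delta/2$ of its centre whose past flights satisfy
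\begin{equation}\label{eq:shadow}
\dist(\tilde\ell_{-j},\ell_{-j})\leq\tfrac12C_1\delta e^{-aj}\leq\tfrac12\varrho(\ell_{-j}),\qquad0\leq j\leq n.
\end{equation}
If the ray of $w$ came from $\partial S$, we could take $w_n$ on its first flight, over $\{f=f_K/2\}$. Then this state of $\Pi$ would also come from $\partial S$, which is impossible. So, discarding a null set, $w$ lies in $\mathrm{Tr}$, is $r$-good for some small $r$, and is a limit of $r$-good states $w_n$ with $n\to\infty$. For these, \eqref{eq:shadow} gives $\varrho(\tilde\ell_{-j})>\frac12C_1re^{-a(n-j)}$. Applying Lemma~\ref{lem:growth} to $\Pi$ in reversed time, we get converging fronts of radius $r/2$ in $U$ with centres tending to $w$. Thus $w\in F_{r/2}$.

Let $h$ be the indicator function of $U^*$, and put $h_\delta=\max\{0,1-\dist(\cdot,F_\delta)/c_2\delta\}$. By the two claims, $h_\delta=h$ and $\nabla h_\delta=0$ on $Y$ outside a set of measure $O(\delta)$. So $h_\delta\to h$ in $L^1(Y)$ while $\norm{\nabla h_\delta}_{L^1(Y)}$ stays bounded. Hence $Dh$ is a finite measure on $Y$, supported in $\mathrm{Tr}$.

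The polar covector of $Dh$ annihilates the flow direction. It is therefore symplectically dual to a non-zero Jacobi field $J$. States whose rays have two or more tangencies lie in countably many submanifolds of codimension $2$, which are $|Dh|$-null \cite[Lemma 3.76]{AFP}. States with one tangency lie in countably many hypersurfaces. On these the polar covector is $|Dh|$-almost everywhere conormal \cite[Theorem 3.77]{AFP}, so $J$ vanishes at the tangency. Thus $|Dh|$-almost every state has a time direction with no tangencies in which $|J|$ is non-decreasing, and so tends to infinity.

Suppose $Dh\neq0$. Then this direction is the same, say forward, on a set $E$ of positive $|Dh|$-measure. The flow preserves $h$ and volume, and is smooth along the forward rays from $E$. Hence
\[
|Dh|(Y)\geq\mathrm{const}\cdot\int_E\mathbf 1_Y(\genflow_t^Kw)\,|J(t)|\,d|Dh|(w).
\]
Integrate over $t\in[\tau,\tau+2\operatorname{diam}S]$ and let $\tau\to\infty$. By Fatou's lemma the right side tends to infinity, a contradiction. So $h$ is constant on the connected set $Y$. But $h=1$ on $U\cap Y$ and $h=0$ on $Y\setminus\mathrm{Tr}$, and both are non-empty open sets.
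\end{proof}

\section{Detecting Corrugations}

We now define the residual set and extract information from it. Fix an obstacle $K^*$. The obstacles near it are the normal graphs $K_\rho$ of $C^2$-small functions $\rho\in C^\infty(\partial K^*)$. Countably many such charts cover $\mathcal O(S,g)$, so it suffices to work in one. We regard functions on $\partial K^*$ as functions on $\partial K_\rho$. For $y\in\partial K_\rho$, let $q(y)>0$ be the cosine of the angle between $\nu(y)$ and the normal geodesic from $\partial K^*$.

Fix a countable dense set $\mathcal D\subset C^\infty(\partial K^*)$, and let $\Lambda(\chi,\psi,N,A)$ be a function of $\chi,\psi\in\mathcal D$ and $N,A\in\mathbb N$. We call $K_\rho$ \emph{$\Lambda$-rough} if for all $\chi,\psi\in\mathcal D$ there are triples $(N,A,\lambda)$, with $A$ arbitrarily large, such that
\begin{equation}\label{eq:rough}
N\geq10m,\qquad\lambda\geq\Lambda(\chi,\psi,N,A),\qquad\norm{\rho-\lambda^{-N}\chi\cos(\lambda\psi)}_{C^{10N}}<A.
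\end{equation}

\begin{proposition}\label{prop:residual}
For any $\Lambda$, the $\Lambda$-rough obstacles are residual in the chart.
\end{proposition}
\begin{proof}
Fix $\chi,\psi$ and $A_0$. The functions $\rho$ satisfying \eqref{eq:rough} for some triple with $A\geq A_0$ form an open set. Given $\rho_0$ and $k$, choose $N>\max\{k,10m\}$ and $A>\max\{A_0,\norm{\rho_0}_{C^{10N}}\}$. For large $\lambda$ the function $\rho_0+\lambda^{-N}\chi\cos(\lambda\psi)$ lies in this set, and it tends to $\rho_0$ in $C^k$. So the set is dense.
\end{proof}

We have no control of the high derivatives of a competing scatterer. The following lemma replaces such control. It says that a first integral is nearly as smooth in the direction variable as its boundary values. The recursion in its proof goes back to \cite{GK,PSU}.

Let $X$ be the geodesic vector field. For a function $u$ of states, write $u=\sum_lu_l$ for its expansion in spherical harmonics on the fibres. Let $\norm u_1$ be the $L^2$ norm of $u$, $Xu$ and the horizontal gradient $\nabla^hu$. Let $H^k_\partial$ be the Sobolev spaces on the states over $\partial S$, defined by the metric of $\partial S$.

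\begin{lemma}\label{lem:pestov}
In any scatterer, let $u$ be a smooth function of states which is constant along billiard rays. Then
\[
\sum_l(1+l)^{2k}\norm{u_l}_1^2\leq B\,C_k\norm u^2_{H^{k+2}_\partial}.
\]
Here $B$ depends on the scatterer but not on $k$, and $C_k$ depends only on $k$ and the metric of $\partial S$.
\end{lemma}
\begin{proof}
Write $X=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$. The Pestov identity with boundary term \cite[Lemma 8]{IP} states that for any smooth $u$,
\[
\norm{\nabla^vXu}^2=\norm{X\nabla^vu}^2-(R\nabla^vu,\nabla^vu)+(m-1)\norm{Xu}^2+P(u).
\]
Here $P$ is a boundary integral, quadratic in the first derivatives of $u$ along the boundary. If $u$ is invariant under reflection over $\partial K$, the contribution of $\partial K$ to $P(u)$ is non-negative, since $K$ is convex \cite[Lemma 9]{IP}. This applies to each $u_l$. The contribution of $\partial S$ is at most $b_l=B'\norm{u_l}^2_{H^1_\partial}$ in absolute value, where $B'$ depends on the scatterer. Let $\Delta$ be the vertical Laplacian. The formulas $[X,\nabla^v]=-\nabla^h$ and $[X,\Delta]=2\operatorname{div}^v\nabla^h+(m-1)X$ now give
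\[
(2l+m-3)\norm{X_-u_l}^2+\norm{\nabla^hu_l}^2\leq(2l+m-1)\norm{X_+u_l}^2+b_l.
\]
Since $Xu=0$, we have $X_+u_l=-X_-u_{l+2}$. So $e_l=(2l+m+1)\norm{X_+u_l}^2$ satisfies $e_l\leq e_{l+2}+b_{l+2}$. As $u$ is smooth, $e_l\to0$, and thus $e_l\leq\sum_{j>l}b_j$. This bounds $\norm{Xu_l}^2+\norm{\nabla^hu_l}^2$ by a multiple of $\sum_{j\geq l}b_j$. The Poincar\'e inequality on $S_K$, applied to $x\mapsto\norm{u_l(x,\cdot)}_{L^2}$, gives the same bound for $\norm{u_l}^2$. Summing over $l$ proves the lemma.
\end{proof}

Let a regular ray reflect at points $y_i$, at times $t_i$ and with angles $\theta_i$. For $\psi\in\mathcal D$, the value $\psi(y_i)$ is a function on nearby rays. Let $J_i$ be its Hamiltonian vector. Then $J_i\in V_{t_i}$, and $d\psi(y_i)\mapsto J_i$ is an isomorphism onto $V_{t_i}$. For a non-zero Jacobi field $J$ and $\chi\in\mathcal D$, put
\[
\alpha(J)=\begin{cases}q(y_i)\,|\chi(y_i)|\cos\theta_i&\text{if }J=\pm J_i\text{ for some }i,\\0&\text{otherwise.}\end{cases}
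\]
By \eqref{eq:noconj} there is at most one such $i$. The next proposition shows that $\alpha(J)$ is recorded in the exit map, and that a competitor can produce it only where $J$ vanishes.

\begin{proposition}\label{prop:detect}
There is a function $\Lambda$, depending only on $(S,g,K^*)$, with the following property. Let $K$ be $\Lambda$-rough and $\sT_L=\sT_K$. Let $\chi,\psi\in\mathcal D$, and let $J$ be a Jacobi field on a pair of matched rays which does not vanish at their endpoints.
\begin{enumerate}[(i)]
\item If $J$ has no zero on the $L$-ray, then $\alpha(J)=0$.
\item Let $\iota$ be an isometry from a neighbourhood of $y\in\partial K$ in $S_K$ onto an open subset of $S'_L$. Suppose that the $L$-ray meets $\iota(y)$ exactly once, with angle $\theta$, and that $J$ is the Hamiltonian vector of the value of $\psi\circ\iota^{-1}$ at this reflection. Then $\alpha(J)=q(y)\,|\chi(y)|\cos\theta$.
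\end{enumerate}
\end{proposition}
\begin{proof}
Let $\sigma$ be the entry vector, and let $z$ be coordinates on entry vectors with $z(\sigma)=0$. Choose $\zeta$ so that $J$ is the Hamiltonian vector of $\zeta\cdot z$ at $\sigma$. Let $\kappa$ be a cutoff with small support in the matched vectors, equal to $1$ near $\sigma$. Extend $Z=(\kappa z,\kappa)$ constantly along $L$-rays, and by zero elsewhere. This is a smooth first integral on $S'_L$. Its values over $\partial S$ are determined by the exit map of $K$. Let $u$ be a component of $Z$ with $du(J)\neq0$.

Take triples as in \eqref{eq:rough} with $A\to\infty$, and set $\mu=\lfloor\lambda^{3/4}\rfloor$ and $s=N-m-3$. Our test function is the first integral
\[
\varphi=G(Z),\qquad G(z,z_0)=\lambda^{(4m-4)/3}\,b(\lambda^{2/3}z)\,e^{-\mathrm i\lambda\zeta\cdot z}\,\kappa_1(z_0).
\]
Here $\kappa_1$ is a cutoff supported in $(\frac12,2)$ with $\kappa_1(1)=1$. The bump function $b\geq0$ is normalised so that $\int|\varphi|\,d\gamma\to1$, where $d\gamma$ is the symplectic volume on rays. The support of $\varphi$ shrinks to the given $L$-ray.

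We first explain the choice of $\Lambda$. Coordinates are taken from a fixed finite atlas, and cutoffs are rescalings of fixed bump functions. The estimates below involve finitely many numbers which do not depend on the triple:
\begin{itemize}
\item the number of reflections of the $K$-ray, and the reciprocals of the cosines of the angles of incidence and of the radii of the neighbourhoods used;
\item $|\zeta|$, the volume of $S'$, and the constant $B$ of Lemma~\ref{lem:pestov} for $S'_L$;
\item $\sup_x\norm{Z(x,\cdot)}_{H^{m+2}}$, and the supremum of $1/|J|$ on the parts of the ray used in Step 1.
\end{itemize}
Eventually $A$ exceeds all of them. From then on, each of the finitely many constants $C$ below can be taken to depend only on $(S,g,K^*)$ and $\chi,\psi,N,A$. We choose $\Lambda\geq A$ so large that each is at most $\Lambda^{1/2}$. A term bounded by $C\lambda^{-N}$ is then $o(\lambda^{1-N})$, and we call it \emph{negligible}.

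By \eqref{eq:rough}, $\norm\rho_{C^N}\leq C$, so the values of $Z$ over $\partial S$ are bounded by $C$ in $C^{N-1}$. Write $Z^\mu$ for the sum of the harmonics of $Z$ of degree at most $\mu$. Lemma~\ref{lem:pestov} with $k=N-3$ gives
\begin{equation}\label{eq:tail}
\norm{Z-Z^\mu}_1\leq C\mu^{-s}.
\end{equation}
The same bound holds in $L^2$ over $\partial S$ and, by the trace theorem, over the pieces of spheres used below.

\emph{Step 1: non-stationary phase.} Let $e$ be a function of states over a region of $S'_L$, or over one of these hypersurfaces, on whose closure $J$ does not vanish. Suppose that
\begin{equation}\label{eq:e}
\norm e_{L^2}\leq C\mu^{-s},\qquad\norm{(\nabla^v)^je}_{L^2}\leq C\mu^j\quad(j\leq8N).
\end{equation}
We claim that $\int e\varphi$ is negligible. The Lipschitz constant of $G$ is at most $C\lambda^{2m}$. So replacing $G(Z)$ by $G(Z^\mu)$ costs at most $C\lambda^{2m}\mu^{-2s}$, which is negligible since $N\geq10m$. The bound on $\sup_x\norm{Z(x,\cdot)}_{H^{m+2}}$ shows that $Z-Z^\mu$ and its vertical gradient are uniformly $O(\mu^{-1})$. It also gives $|(\nabla^v)^jZ^\mu|\leq C\mu^{j-1}$ for $1\leq j\leq8N+1$. Along the ray, $|\nabla^v(\zeta\cdot z)|=|J|$. So the phase of $G(Z^\mu)$ has vertical gradient at least $\lambda/C$ on its support. Each integration by parts in the fibre gains a factor $\mu/\lambda$. After $8N$ of them the integral is at most $C\lambda^{2m-2N}$, which proves the claim.

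\emph{Step 2: conservation of flux.} Where the ray crosses a hypersurface transversally, define the flux
\[
I=\int(u-u^\mu)\,\varphi\,d\gamma,
\]
integrating over the nearby states on that hypersurface. We have $X((u-u^\mu)\varphi)=e\varphi$, where $e=X(u-u^\mu)=-Xu^\mu$. This function has degree at most $\mu+1$, so it satisfies \eqref{eq:e} by \eqref{eq:tail}. Now apply Stokes' theorem. There is no contribution from $\partial L$, because $(u-u^\mu)\varphi$ is invariant under reflection.

In case (i) it follows that $I_{\rm exit}-I_{\rm entry}$ is negligible. In case (ii), take $r$ so small that the ball of radius $3r$ about $\iota(y)$ in $S'_L$ lies in the image of $\iota$ and is visited only once by the ray. Remove the ball of radius $r$, and let $I_-$ and $I_+$ be the fluxes where the ray enters and leaves it. Then $(I_{\rm exit}-I_{\rm entry})-(I_+-I_-)$ is negligible.

\emph{Step 3: evaluation of flux.} We compute $I_{\rm exit}-I_{\rm entry}$ and $I_+-I_-$ by the same method. In each case the map $\beta$ from incoming to outgoing rays is given by reflections on $\partial K$. It is the exit map in the first case and a single reflection in the second.

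In each case $u$ is bounded by $C$ in $C^s$ as a function of the incoming ray. In the first case this is clear. In the second, use Lemma~\ref{lem:pestov} and the trace theorem on the spheres of radii $r$ and $2r$. They bound in $L^2$ the derivatives of $u$ of order up to $N-3$ along each of the two vertical foliations. These foliations of the space of incoming rays are determined by $g$, and are complementary by \eqref{eq:noconj}. The interior elliptic estimate therefore bounds $u$ in $H^{N-3}$, and hence in $C^s$.

Mollifying at scale $1/\mu$, with a kernel whose moments of orders $1,\dots,s$ vanish, gives a function $\tilde u$ of the incoming ray with
\[
\norm{u-\tilde u}_{C^j}\leq C\mu^{j-s}\quad(j\leq2),\qquad\norm{\tilde u}_{C^j}\leq C\mu^j\quad(j\leq8N).
\]
Define $\beta_0$ like $\beta$, but with $\rho$ replaced by $\rho-\lambda^{-N}\chi\cos(\lambda\psi)$. By \eqref{eq:rough}, $\beta_0^{\pm1}$ are bounded by $C$ in $C^{10N-1}$. Up to errors bounded by $C\lambda^{-N}$, the corrugation leaves each reflection point fixed and tilts the normal by $\lambda^{1-N}q\chi\sin(\lambda\psi)\nabla\psi$. By the law of reflection, this changes the tangential velocity by $2\cos\theta_i$ times the tilt. Hence, in coordinates,
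\begin{equation}\label{eq:first}
\beta_0^{-1}\beta=\mathrm{id}+\lambda^{1-N}\sum_i\pm2\,q(y_i)\chi(y_i)\cos\theta_i\,\sin(\lambda\psi(y_i))\,J_i+O(C\lambda^{-N}).
\end{equation}
Thus $u^\mu-\tilde u$ on the incoming side and $u^\mu-\tilde u\circ\beta_0^{-1}$ on the outgoing side satisfy \eqref{eq:e}, after they are cut off near the ray. By Step 1, the difference of the fluxes is, up to a negligible term,
\[
\int\big(\tilde u-\tilde u\circ\beta_0^{-1}\beta\big)\,\varphi\,d\gamma.
\]
Insert \eqref{eq:first} and substitute $z=\lambda^{-2/3}\tilde z$. The phases become
\[
\text{const}+\lambda^{1/3}\big(\pm d(\psi(y_i))-\zeta\big)\cdot\tilde z+O(\lambda^{-1/3}).
\]
So $|\int\sin(\lambda\psi(y_i))\varphi\,d\gamma|$ tends to $\frac12$ if $J=\pm J_i$, and to $0$ otherwise. We conclude that
\[
\lambda^{N-1}|I_{\rm exit}-I_{\rm entry}|\to\alpha(J)\,|du(J)|,\qquad
\lambda^{N-1}|I_+-I_-|\to q(y)\,|\chi(y)|\cos\theta\,|du(J)|.
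\]
Both assertions now follow from Step 2.
\end{proof}

Let $\mathcal R$ consist of the obstacles which are $\Lambda$-rough, for this $\Lambda$, in one of the charts. It is residual by Proposition~\ref{prop:residual}. \emph{From now on $K\in\mathcal R$ and $\sT_L=\sT_K$.} Genericity will be used only through the next two corollaries.

\begin{corollary}\label{cor:focus}
On matched rays, the Jacobi fields which vanish at a given reflection of the $K$-ray all vanish at one time on the $L$-ray.
\end{corollary}
\begin{proof}
These fields form a Lagrangian subspace $V$. By Proposition~\ref{prop:detect}(i), every field in a dense subset of $V$ has a zero on the $L$-ray. The focal times of a Lagrangian subspace are isolated, so only finitely many times occur. Thus $V$ is a finite union of subspaces, each vanishing at one time, and it equals one of them.
\end{proof}

\begin{corollary}\label{cor:known}
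Let $\iota$ be an isometry from an open subset of $S_K$ onto an open subset of $S'_L$. Then for an open dense set of incoming states $w$ over $\partial K$ in its domain, the $K$-ray through $w$ and the $L$-ray through $d\iota(w)$ are matched.
\end{corollary}
\begin{proof}
By Propositions \ref{prop:matched} and \ref{prop:dense}, for an open dense set of $w=(y,v)$ the $L$-ray through $d\iota(w)$ is matched with some $K$-ray. We may assume that it meets $\iota(y)$ only once, since by \eqref{eq:noconj} two reflection points cannot coincide on an open set of rays. Choose $\psi$ with $d\psi(y)\neq0$. By Proposition~\ref{prop:detect}(ii) the $K$-ray has a reflection, independent of $\chi$, with
\[
q(y_i)\,|\chi(y_i)|\cos\theta_i=q(y)\,|\chi(y)|\cos\theta\quad\text{for all }\chi\in\mathcal D.
\]
Hence $y_i=y$ and $\theta_i=\theta$. On a smaller open dense set we may take $i$ locally constant. Let $\eta$ and $\eta_i$ be the tangential momenta of $w$ and of this reflection. The symplectic forms agree, so $d\eta_i\wedge dy=d\eta\wedge dy$. It follows that locally $\eta_i=\eta+\omega(y)$ for a $1$-form $\omega$. But $|\eta+\omega(y)|=|\eta|$ for an open set of $\eta$, so $\omega=0$. Thus the $K$-ray passes through $w$.
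\end{proof}

\section{Extending Partial Isometries}

For $c<0$ put $\Omega_c=S_K\cap\{f>c\}$. A \emph{partial isometry of level $c$} is a local isometry $\iota:\Omega_c\to S'_L$ which fixes $\partial S$ pointwise and maps $\partial K\cap\Omega_c$ into $\partial L$. In this section we fix such a map and a point $p\in S_K$ with $f(p)=c$, and extend $\iota$ across $p$.

A ray may cross the unknown region $\{f\leq c\}$ many times. The first lemma shows that the two scatterers nevertheless agree on its visits to $\Omega_c$.

\begin{lemma}\label{lem:visits}
For an open dense set of states $w$ over $\Omega_c$, the $K$-ray through $w$ and the $L$-ray through $d\iota(w)$ are matched.
\end{lemma}
\begin{proof}
Since $f$ is convex, the flight through $w$ stays in $\Omega_c$ in one time direction, until it reaches $\partial S$ or $\partial K$. In the first case apply Propositions \ref{prop:matched} and \ref{prop:dense}, and in the second apply Corollary~\ref{cor:known}.
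\end{proof}

Let $Q$ be the set of unit vectors $v$ at $p$ with $df(v)\leq0$ and, if $p\in\partial K$, also $\langle v,\nu\rangle\leq0$. Put $Q_0=Q\cap(-Q)$. Since $m\geq3$, the set $Q$ is connected and $Q_0\neq\emptyset$. For $v\in Q$ and small $t>0$, the point $\exp_p(-tv)$ lies in the interior of $\Omega_c$.

Through any $x\in\Omega_c$ near $p$ there is a geodesic tangent to the level set of $f$ and, if $p\in\partial K$, to that of $\dist(\cdot,K)$. It stays in $\Omega_c$ for a fixed time, and its direction tends to $Q_0$ as $x\to p$. Using these geodesics and the sets $\exp_p(-tQ)$, any two points of $\Omega_c$ which tend to $p$ can be joined in $\Omega_c$ by paths of length tending to $0$. Since $d\iota$ is parallel, $\iota$ and $d\iota$ have limits at $p$. Let $p'$ be the limit of $\iota$. Then $p'\notin\partial S$, for otherwise Lemma~\ref{lem:visits} would match rays passing near $p$ with arbitrarily short chords of $\partial S$.

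Lemma~\ref{lem:visits} says nothing about the order or the times of the visits. The next lemma supplies this for rays which leave $\Omega_c$ only briefly.

\begin{lemma}\label{lem:short}
If $\varepsilon>0$ is small, then for all states $w$ sufficiently close to $\flow_{-\varepsilon}(Q_0)$,
\[
\genflow^L_{2\varepsilon}(d\iota(w))=d\iota(\genflow^K_{2\varepsilon}(w)).
\]
On $[0,2\varepsilon]$ the two rays both miss the obstacles, both touch them, or both reflect transversally.
\end{lemma}
\begin{proof}
Fix $v_0\in Q_0$. Since $d\iota$ has a limit at $p$, the geodesic through $v_0$ is mapped to a geodesic through $p'$ which can meet $L$ only at $p'$. So the identity holds at $w_0=\flow_{-\varepsilon}(v_0)$. For $w$ near $w_0$, put $w^+=\genflow^K_{2\varepsilon}(w)$, and define $\hat w$ near $w^+$ by $d\iota(\hat w)=\genflow^L_{2\varepsilon}(d\iota(w))$. The map $w\mapsto\hat w$ is a local homeomorphism. So for an open dense set of $w$, Lemma~\ref{lem:visits} applies to both $w$ and $\hat w$. These states then lie on the same regular $K$-ray, say $\hat w=\genflow_{\hat t}^K(w)$.

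Let $t_1$ be the time in $[0,2\varepsilon]$ at which this ray reflects, with $t_1=\varepsilon$ if there is none. Take a Jacobi field $J$ on it with $J(t_1)=0$ and $|J'(t_1)|=1$. Let $J^L$ be the field on the $L$-ray with the corresponding data at time $0$. Since $m-1\geq2$, we can choose $J$ so that $J^L$ is tangent to $\partial L$ at its reflection in $[0,2\varepsilon]$, if there is one. The increment \eqref{eq:kick} is then $O(|J^L|)$, uniformly in the angle. So $|J^L(2\varepsilon)|\leq C\varepsilon$ with $C$ independent of $\varepsilon$. The states $w$ and $\hat w$ remain on a common $K$-ray as $w$ varies, so $|J(\hat t)|=|J^L(2\varepsilon)|$. By \eqref{eq:noconj}, $|\hat t-t_1|\leq C\varepsilon$.

For small $\varepsilon$ this places $\hat w$ on the same flight as $w^+$. By continuity, $\hat w=\flow_{\tau(w)}(w^+)$ for all $w$ near $w_0$, where $\tau$ is continuous and $\tau(w_0)=0$. Away from at most two smooth hypersurfaces of tangent rays, both maps are smooth and preserve the Liouville form, so $d\tau=0$ there. Hence $\tau=0$.

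By \eqref{eq:kick}, the derivative of either time $2\varepsilon$ map is locally unbounded exactly at the tangent rays, and only on the side of the reflecting rays. This proves the last assertion.
\end{proof}

Fix such an $\varepsilon$. Near $Q$ define the smooth map $\Phi=\flow'_\varepsilon\circ d\iota\circ\flow_{-\varepsilon}$, where $\flow'$ is the geodesic flow of $S'$. When $p$ lies on an obstacle, we now identify the two mirrors on a full neighbourhood of $p$.

\begin{lemma}\label{lem:mirror}
Suppose $p\in\partial K$. There is an isometry $\Psi$ from a neighbourhood of $p$ in $\partial K$ into $\partial L$, with $\Psi(p)=p'$, such that
\begin{equation}\label{eq:mirror}
\Phi(y,v)=\Psi_*(y,v)
\end{equation}
for all $(y,v)$ near $Q$ with $y\in\partial K$ and $\langle v,\nu\rangle\leq0$. Here $\Psi_*$ is the linear extension of $d\Psi$ which preserves outward normals.
\end{lemma}
\begin{proof}
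For $\langle v,\nu\rangle<0$, let $\gamma_{y,v}$ be the $L$-ray starting from $d\iota(\flow_{-\varepsilon}(y,v))$. We use the following observation twice.
\begin{quote}
$(*)$ Suppose that, on an open set of $(y,v)$, the rays $\gamma_{y,v}$ have no tangency on $[0,2\varepsilon]$, and the non-zero Jacobi fields obtained by varying $v$ have strictly increasing length at time $2\varepsilon$. Then for fixed $y$, and $v$ in a connected open subset, the rays pass through a common point at a common time.
\end{quote}
Indeed, these lengths are strictly decreasing at time $0$. For a dense set of $(y,v)$, the fields vanish simultaneously by Lemma~\ref{lem:visits} and Corollary~\ref{cor:focus}. By convexity they do so in $(0,2\varepsilon)$. By continuity the same holds for all $(y,v)$, and Proposition~\ref{prop:focus} applies.

First take $(y,v)$ near some $v_0\in Q_0$. By Lemma~\ref{lem:short}, the ray $\gamma_{y,v}$ has one transversal reflection on $[0,2\varepsilon]$ and $(*)$ applies. Call the common point $\Psi(y)$ and the common time $\varepsilon+\tau(y)$.

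Suppose $\Psi(y)\notin\partial L$. Then it precedes the reflection for all these $v$, or follows it for all of them. In the first case we work with incoming geodesics, and in the second with outgoing ones. By Lemma~\ref{lem:short}, $d\iota$ induces a smooth symplectic map on these geodesics which takes those tangent to $\partial K$ to those tangent to $\partial L$. Let $v$ tend to a tangent direction at $y$. In the limit, every Jacobi field vanishing at $y$ corresponds to one vanishing at $\Psi(y)$. The characteristic field of the tangent hypersurface is among them, and its image vanishes at the point of tangency with $\partial L$. By \eqref{eq:noconj} this point is $\Psi(y)$, a contradiction.

So $\Psi(y)$ is the reflection point, and $\Psi$ and $\tau$ are smooth. Let $\eta$ and $\eta'$ be the tangential momenta at $y$ and $\Psi(y)$. Invariance of the Liouville form gives $\Psi^*\eta'=\eta+d\tau$. In particular $d\Psi$ is invertible. By Lemma~\ref{lem:short}, $|\eta'|\to1$ as $|\eta|\to1$. So the affine map $\eta\mapsto\eta'$ takes an open piece of the unit sphere into the unit sphere. In dimension $m-1\geq2$, two ellipsoids with a common open piece coincide. Hence $d\tau=0$ and $\Psi$ is an isometry. The geodesic through $v_0$ shows that $\Psi(p)=p'$ and $\tau(p)=0$. This proves \eqref{eq:mirror} near $v_0$.

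Now identify the incoming hemispheres at points near $p$ by a frame adapted to $\nu$. Choose a small connected neighbourhood of $Q$ in the closed hemisphere. Its strictly incoming part $W$ is connected. Fix $y$ near $p$, and let $W_y$ be the set of $v\in W$ such that \eqref{eq:mirror} holds near $(y,v)$. It is open and non-empty. Let $v_1\in W$ be a limit point of $W_y$. By continuity, $\gamma_{y,v_1}$ reflects transversally at $\Psi(y)$ at time $\varepsilon$, and the fields in $(*)$ vanish there. So $(*)$ applies on a product neighbourhood of $(y,v_1)$. For each $\tilde y$ near $y$ this neighbourhood meets $W_{\tilde y}$, so the common point and time are $\Psi(\tilde y)$ and $\varepsilon$. The Liouville form again gives $\Psi^*\eta'=\eta$, so $v_1\in W_y$. Thus $W_y=W$. Tangent directions follow by continuity.
\end{proof}

The recovery of normal derivatives from tangent rays in the next lemma follows Stefanov and Uhlmann \cite{SU}.

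\begin{lemma}\label{lem:jets}
In boundary normal coordinates $(y,r)$, identified by $\Psi$, the metrics $g$ and $g'$ agree to infinite order at $r=0$ near $p$.
\end{lemma}
\begin{proof}
Let $h$ and $h'$ be the dual metrics on the level sets of $r$. They agree at $r=0$. Suppose that $h-h'=O(r^k)$ with $k\geq1$. For $x$ near $\exp_p(-\varepsilon v_0)$, where $v_0\in Q_0$, put $T=\dist_g(x,\cdot)$ and $T'=\dist_{g'}(\iota(x),\cdot)$. The distances are taken in $S$ and $S'$, so these functions are smooth near $p$ and $p'$. Subtracting the eikonal equations, we find that $E=T-T'$ satisfies
\[
(T_r+T'_r)E_r+h(d_yT+d_yT',d_yE)=(h'-h)(d_yT',d_yT').
\]
On the open set of $(x,y)$ where $T_r<0$ at $r=0$, Lemma~\ref{lem:mirror} gives $E=0$ and $T_r=T'_r$ at $r=0$. On this set the equation yields $E=O(r^{k+1})$, and then
\[
2T_r\,\partial_r^{k+1}E=\partial_r^k(h'-h)(d_yT,d_yT)\quad\text{at }r=0.
\]
By continuity this persists where the geodesic from $x$ is tangent to $\partial K$ at $y$. There $T_r=0$. So at each $y$ near $p$ the quadratic form $\partial_r^k(h'-h)$ vanishes on an open set of unit covectors, and hence identically.
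\end{proof}

We can now fill in both mirrors with the same piece of $K$, which leaves a local problem without obstacles.

\begin{proposition}\label{prop:extend}
There is an isometry from a neighbourhood of $p$ in $S_K$ onto an open subset of $S'_L$ which agrees with $\iota$ on $\Omega_c$ near $p$ and maps $\partial K$ into $\partial L$.
\end{proposition}
\begin{proof}
If $p\notin K$, then $p'\notin L$ by Lemma~\ref{lem:short}, and we let $\hat S$ be the interior of $S'_L$. If $p\in\partial K$, we form $\hat S$ by attaching to that interior a small neighbourhood of $p$ in $K$, using $\Psi$ and boundary normal coordinates. By Lemma~\ref{lem:jets}, $\hat S$ has a smooth metric.

Extend $\iota$ by the identity on $K\cap\{f>c\}$ near $p$, and call the result $\hat\iota$. At a point $y\in\partial K\cap\Omega_c$ near $p$, apply \eqref{eq:mirror} to a direction tangent to both $\partial K$ and the level set of $f$. This shows that $\iota(y)=\Psi(y)$. So $\hat\iota$ is a smooth local isometry into $\hat S$ on all of $\{f>c\}$ near $p$. Take a point $x$ on the outward normal geodesic of $\{f=c\}$ at $p$, close to $p$. The map $\exp_{\hat\iota(x)}\circ\,d\hat\iota\circ\exp_x^{-1}$ extends $\hat\iota$ to a diffeomorphism near $p$. Pulling back the metric of $\hat S$, we obtain a metric $\hat g$ near $p$ which equals $g$ on $\{f\geq c\}$.

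Let $x_1,x_2\in\{f=c\}$ be close to $p$, and let $\gamma$ be the geodesic through them. Label them so that $\gamma(0)=x_1$ precedes $x_2$ and $\dot\gamma(0)$ is close to $Q$. Let $\hat\gamma$ be the geodesic of $\hat S$ which agrees with $\hat\iota\circ\gamma$ on $[-\varepsilon,0)$. We claim that it also agrees with $\hat\iota\circ\gamma$ just after $x_2$. Since $\hat\iota$ is a local isometry, it suffices to compare velocities at one time after $x_2$.

If $\gamma$ does not meet $K$ near $p$, then $\dot\gamma(0)$ is close to $Q_0$, and the claim follows from Lemma~\ref{lem:short}. Otherwise, by \eqref{eq:mirror}, $\hat\gamma$ enters $K$ at the same time, point and velocity as $\gamma$. So the two coincide in $K$ near $p$. If $\gamma$ is in $K$ at some time after $x_2$, the claim follows. If not, $\gamma$ leaves $K$ at or before $x_2$, with reversed velocity close to $Q$. The claim then follows from \eqref{eq:mirror} for the reversed geodesic.

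Thus $x_1$ and $x_2$ are joined by short geodesics of equal length for $g$ and $\hat g$. Proposition~\ref{prop:suv} gives an isometry between these metrics on $\{f\leq c\}$ near $p$ which fixes $\{f=c\}$. It joins smoothly with the identity on $\{f\geq c\}$, since both are the identity in normal coordinates of this hypersurface. So $\hat\iota$ extends to an isometry from a neighbourhood of $p$ in $S$ into $\hat S$. If $p\in\partial K$, this isometry maps geodesics coming from $\Omega_c$ to geodesics, so by \eqref{eq:mirror} its differential over $\partial K$ is $\Psi_*$. Its restriction to $S_K$ is the required map.
\end{proof}

\section{Proof of Theorem 1}

Every component of $\Omega_c$ meets $\partial S$. Indeed, at a point of $S_K\setminus\partial S$ take a geodesic tangent to the level set of $f$, and also to $\partial K$ if the point lies on it. Along this geodesic $f$ increases, so the maximum of $f$ on a component is attained on $\partial S$. A local isometry on a connected manifold is determined by its differential at one point. Hence there is at most one partial isometry of each level.

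The boundary distance functions agree near the diagonal. So by Proposition~\ref{prop:suv}, the identification of boundary normal coordinates is a partial isometry for $c<0$ close to $0$. Let $c^*$ be the infimum of the levels of partial isometries, and suppose it is finite. By uniqueness, the partial isometries combine to one of level $c^*$. Proposition~\ref{prop:extend} extends it across each point of $S_K\cap\{f=c^*\}$. Each such point lies in the closure of $\Omega_{c^*}$, so the germ of the extension there is unique. These germs therefore form a continuous section of the sheaf of local isometries over the compact set $S_K\cap\{f\geq c^*\}$. Such a section extends to a neighbourhood, which contains $\Omega_c$ for some $c<c^*$. This contradicts the choice of $c^*$.

We thus have a local isometry $\iota:S_K\to S'_L$ which fixes $\partial S$ and maps $\partial K$ into $\partial L$. Both manifolds are compact and connected, so $\iota$ is a covering map. A point of $\partial S$ has only one preimage, so $\iota$ is an isometry. This establishes the main result.

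\mainthm*

\end{document}
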